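\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cory}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{eg}{Example}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand\la{\lambda}
\newcommand\ls{\leqslant}
\newcommand\gs{\geqslant}
\newcommand\hs[1]{\tilde{\mathfrak S}_{#1}}
\newcommand\pr{\operatorname{pr}}
\newcommand\lev{\operatorname{lev}}
\newcommand\st[2]{\langle #1,#2\rangle}
\newcommand\bbz{\mathbb Z}
\newcommand\cf{\mathcal F}
\newcommand\cg{\mathcal G}
\newcommand\D{\mathrm D}
\newcommand\assume[1]{\par\medskip\noindent\fbox{\parbox{0.97\linewidth}{#1}}\par\medskip}

\title{Triangular decomposition matrices for spin representations\\ of symmetric groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

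\begin{document}
\maketitle

\begin{abstract}
We prove that the reduced spin decomposition matrices of the symmetric groups are triangular in every odd characteristic $p$. This is the spin version of James's theorem on $p$-regular partitions, and was previously known for $p=3$ and $p=5$. We give an explicit set of strict partitions labelling the irreducible modular spin characters, and an explicit order for which the matrix is triangular. We also find the diagonal entries, together with all the entries in certain larger diagonal blocks. The proof constructs a monomial basis of the basic representation of type $A^{(2)}_{p-1}$ whose leading terms in the Fock space are given by arc diagrams.
\end{abstract}

\tableofcontents

\section{Introduction}

One of the first things one learns about the symmetric group $\mathfrak S_m$ in characteristic $p$ is that its decomposition matrix is unitriangular \cite{james}. The irreducible Brauer characters are labelled by the $p$-regular partitions. The one labelled by $\mu$ occurs once in the ordinary character labelled by $\mu$, and otherwise only in ordinary characters with smaller labels.

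This paper concerns the same question for the spin characters of a double cover $\hs m$, with $p$ odd. The ordinary spin characters are labelled by strict partitions. Is there a set of strict partitions which plays the part of the $p$-regular partitions, and makes the decomposition matrix triangular? Since spin characters can come in associate pairs, the question is asked for the \emph{reduced} decomposition matrix, in which each pair is combined, and the diagonal entries are allowed to differ from $1$.

Bessenrodt, Morris and Olsson \cite{bmo} gave a positive answer for $p=3$, using the partitions in Schur's partition theorem. Andrews, Bessenrodt and Olsson \cite{abo} did the same for $p=5$. To our knowledge the question has remained open for every $p\gs7$, though three later results come near it. Brundan and Kleshchev labelled the irreducible modules by restricted $p$-strict partitions \cite{bk1,bk2}, and their regularisation theorem \cite{bkreg} finds a leading composition factor in each ordinary character. This does not give triangularity, because not every irreducible module arises as a leading factor: for $p=5$, no strict partition regularises to $(5^2,2,1)$. Brunat and Gramain \cite{bg} constructed basic sets for $\hs m$ by means of perfect isometries, a method which does not control the shape of the matrix. Tsuchioka and Watanabe \cite{tw} generalised Schur's partitions to all odd $p$, and proved that their sets carry the basic crystal of type $A^{(2)}_{p-1}$. So these sets have the right size, but a crystal structure does not by itself give triangularity.

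Our main result (Theorem~\ref{main}) answers the question for every odd prime. The labels are the \emph{sparse} partitions, which are defined by conditions on the parts lying near consecutive multiples of $p$. The theorem also gives a closed formula for every decomposition number whose two labels have the same \emph{profile}, and in particular for the diagonal entries. The order we use is not the dominance order. The example at the end of the paper shows why: for $p=7$, two different indecomposable projective characters can have the same dominance-maximal constituent. Our labels are presumably closely related to those in \cite{tw}. We make no use of this, and claim no novelty for their enumeration.

The method has a parallel in Fayers's work on spin blocks of defect $2$ \cite{fay}. He builds vectors in the Fock space by applying divided powers along a chain of Scopes--Kessar pairs. He keeps control of their extreme terms by showing that a partition which receives all its addable $i$-nodes keeps its place in the order, so that only the remaining partitions need a local calculation. We work with groups of rows, in blocks of any weight. The upper rows of a partition follow a chain of bar-cores, receiving every available node, while the rows below them are released in groups and moved into position one node at a time. The resulting monomials are relatives of the ladder monomials in \cite{bmo,llt,lt}. The arc diagrams in our local calculation are modelled on those for the Lie superalgebra $\mathfrak q(n)$ \cite{bru,sz}, and on the known bases of fundamental modules in type $B$ \cite{kn,marsh}. The dimension count in Section~\ref{countsec} is an instance of the factorisation of Demazure characters in \cite{fl}.

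Sections \ref{combsec} and \ref{focksec} contain background. In Section~\ref{sparsesec} we define sparse partitions and state the main theorem. In Sections \ref{ladsec} and \ref{monsec} we construct the monomials and find their leading terms. We show that they form a basis in Section~\ref{countsec}, and deduce the main theorem in Section~\ref{spinsec}.

\section{Combinatorial background}\label{combsec}

\assume{We fix an odd integer $h=2n+1\gs3$. When we discuss spin characters, $h$ is prime and is the characteristic. We write $[t]=\{1,\dots,t\}$.}

\subsection{Partitions and residues}

We identify a partition $\la$ with its set of nodes $\{(r,c): 1\ls c\ls\la_r\}$. It is \emph{strict} if no positive part is repeated, and \emph{$h$-strict} if every repeated part is divisible by $h$. The \emph{residue} of $(r,c)$ depends only on $c$, and follows the periodic pattern
\[
0,1,\dots,n-1,n,n-1,\dots,1,0,\quad0,1,\dots
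\]
of period $h$, starting at $c=1$. A node of residue $i$ is an \emph{$i$-node}.

\subsection{Windows and profiles}

For $j\gs1$, \emph{window $j$} is the set of integers from $jh-n$ to $jh+n$. Window $0$ is $\{0,\dots,n\}$. We say that a row lies in the window containing its length. A row passes from one window to the next exactly when an $n$-node is added to it.

For an $h$-strict partition $\la$, let $B_j(\la)$ be the multiset of integers $a$ with $-n\ls a\ls n$ for which $jh+a$ is a positive part of $\la$. Only $0$ can be repeated in $B_j(\la)$. For $j\gs1$ and $i<n$, adding an $i$-node to a row in window $j$ changes $B_j(\la)$ by an \emph{$i$-move}. This is one of the replacements
\[
i\mapsto i+1,\qquad -i-1\mapsto-i,
\]
subject to not creating a repeated non-zero entry. For $i=0$ these are $0\mapsto1$ and $-1\mapsto0$.

Let $k_j(\la)$ be the number of positive parts of $\la$ in window $j$, and $s_j(\la)$ their sum. The \emph{profile} $\pr(\la)$ is the sequence of pairs $(k_j(\la),s_j(\la))$. We order pairs lexicographically, and we order profiles by comparing them at the \emph{largest} $j$ where they differ. This is a total order on profiles.

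\subsection{An order on subsets}

For $Y\subseteq[n]$, write $Y^c=[n]\setminus Y$, and for $0\ls t\ls n$ let $|Y|_t$ be the number of elements of $Y$ greater than $t$. We write $Y\preccurlyeq Y'$ if $|Y|_t\ls|Y'|_t$ for all $t$. An \emph{$i$-step} on $Y$ means replacing $i\in Y$ with $i+1\notin Y$ if $1\ls i<n$, or adjoining $1\notin Y$ if $i=0$.

\section{The Fock space and spin characters}\label{focksec}

\subsection{The Fock space}

Let $\mathfrak g$ be the Kac--Moody algebra of type $A^{(2)}_{2n}$, with simple roots $\alpha_0,\dots,\alpha_n$ numbered so that $\alpha_0$ is the shortest. Let $f_0,\dots,f_n$ be its negative Chevalley generators, and put $f_i^{(d)}=f_i^d/d!$.

We use the Fock space of \cite{kmpy,lt}, specialised at $q=1$. This is a $\mathfrak g$-module $\cf$ over $\mathbb C$ with the $h$-strict partitions as a basis. By the formul\ae{} in \cite[Section 3.1]{fay},
\begin{equation}\label{actF}
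f_i^{(d)}\la=\sum_\nu N(\la,\nu)\,\nu,
\end{equation}
summing over the $h$-strict partitions $\nu$ obtained from $\la$ by adding $d$ nodes of residue $i$. Here $N(\la,\nu)$ is a product over those $j\gs1$ for which a node is added in column $jh+1$ and none is added in column $jh$. The factor for $j$ is $2$ if $jh$ occurs in $\la$ an odd number of times, and $0$ otherwise.

The empty partition generates the irreducible module $V$ of highest weight $\Lambda_0$. A \emph{monomial} is a vector $f_{i_N}^{(d_N)}\cdots f_{i_1}^{(d_1)}\varnothing$. Let $V_\bbz$ be the $\bbz$-span of the monomials, and $V_m$ the part of $V$ of degree $m$.

Let $\cg$ be the vector space with a basis $\{\chi_\la\}$ indexed by strict partitions. Define $\pi:\cf\to\cg$ by sending non-strict partitions to $0$, and a strict partition $\la$ to $2^{e/2}\chi_\la$, where $e$ is the number of positive parts of $\la$ divisible by $h$. Then $\cg$ is a quotient module of $\cf$, and \eqref{actF} gives
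\begin{equation}\label{actG}
f_i^{(d)}\chi_\la=\sum_\nu2^{b(\la,\nu)/2}\chi_\nu.
\end{equation}
The sum is now over strict $\nu$, and $b(\la,\nu)$ is the number of $j\gs1$ such that exactly one node is added in the two columns $jh$, $jh+1$. Since $V$ is irreducible, $\pi$ is injective on $V$.

\subsection{Spin characters}

Suppose $h$ is prime and $m\gs4$. Each strict partition $\la$ of $m$ labels either a self-associate irreducible spin character $\chi$ of $\hs m$, or an associate pair $\chi_\pm$. We identify $\chi_\la$ with $\chi$ or $(\chi_++\chi_-)/\sqrt2$ accordingly. Let $\Phi_m$ be the set of class functions obtained in the same way from the irreducible spin Brauer characters in characteristic $h$. The \emph{reduced decomposition numbers} $\D_{\la\phi}$ are defined by
\[
\chi_\la=\sum_{\phi\in\Phi_m}\D_{\la\phi}\,\phi\qquad\text{on $h$-regular elements.}
\]
This is the convention of \cite{fay}. Each $\D_{\la\phi}$ is non-negative and lies in $\bbz\cup\sqrt2\,\bbz$. It vanishes if and only if all the corresponding ordinary decomposition numbers vanish. Put
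\[
P_\phi=\sum_\la\D_{\la\phi}\chi_\la\in\cg.
\]
The following known theorem is all the representation theory we need.

\begin{thm}\label{bk}
The vectors $P_\phi$, for $\phi\in\Phi_m$, form a $\bbz$-basis of $\pi(V_\bbz\cap V_m)$. The image under $\pi$ of a monomial of degree $m$ is a combination of the $P_\phi$ with non-negative coefficients.
\end{thm}

The second statement holds because $f_i$ acts on $\cg$ as a positive multiple of $i$-induction, by Morris's branching rule \cite{mo} and the classification of blocks \cite{hump}; see \cite{lt}. The first is Brundan and Kleshchev's identification of the Grothendieck group of projective supermodules with $V_\bbz$, under which the Cartan pairing becomes the Shapovalov form \cite{bk1}, \cite[Part II]{kl}. In our normalisation this form is the one for which the $\chi_\la$ are orthonormal.

\section{Sparse partitions}\label{sparsesec}

\subsection{Arc diagrams}

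Take $X,Y\subseteq[n]$. Write the positions $1,\dots,n$ from left to right, and mark position $t$ with
\[
\times\ \text{ if }t\in X\cap Y,\qquad+\ \text{ if }t\in Y\setminus X,\qquad-\ \text{ if }t\in X\setminus Y,\qquad\circ\ \text{ otherwise}.
\]
Working from left to right, join each $\times$ by an arc to the nearest $\circ$ on its left which has not yet been joined, if there is one. A $\times$ or $\circ$ which is not on an arc is \emph{free}. Arcs do not cross, no free symbol lies beneath an arc, and every free $\times$ is to the left of every free $\circ$.

Let $c_1<\dots<c_z$ be the positions of the free crosses, and write $z=z(X,Y)$. This number is the greatest excess of crosses over circles in an initial segment, so $z=\max_{0\ls t\ls n}(|X\cap[t]|+|Y\cap[t]|-t)$. Define
\begin{equation}\label{kdef}
k(X,Y)=|X|+|Y|-z(X,Y)=\min_{0\ls t\ls n}\bigl(t+|X|_t+|Y|_t\bigr).
\end{equation}
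The last expression shows that $|X|\ls k(X,Y)\ls n$.

\begin{lemma}\label{ymin}
Let $k=k(X,Y)$, and let $Y^\circ$ consist of the smallest $k-|X|$ elements of $X^c$. Then $Y^\circ\preccurlyeq Y$, and $k(X,Y')=k$ whenever $Y^\circ\preccurlyeq Y'\preccurlyeq Y$.
\end{lemma}

\begin{proof}
We have $|Y^\circ|_t=\max(0,k-t-|X|_t)$, which is at most $|Y|_t$ by \eqref{kdef}. Since $X\cap Y^\circ$ is empty, $k(X,Y^\circ)=|X|+|Y^\circ|=k$. Finally, \eqref{kdef} shows that $k(X,Y')$ is weakly increasing in $Y'$.
\end{proof}

Let $B$ be a multiset of integers from $-n$ to $n$ with no repeated non-zero entry. A position $t\in[n]$ is \emph{full} if $t,-t\in B$, \emph{empty} if $t,-t\notin B$, and \emph{single} otherwise. When $B$ is a set, we call position $0$ full if $0\in B$ and empty otherwise. Consider the following conditions on $B$:
\begin{itemize}
\item at a position $t$ marked $+$, we have $t\in B$ and $-t\notin B$, and at a position marked $-$ the reverse holds;
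\item every arc has one end full and the other end empty;
\item every free $\circ$ is empty.
\end{itemize}
We complete these conditions in two ways.
\begin{itemize}
\item $R(X,Y)$ consists of the sets $B$ satisfying them for which the positions $0,c_1,\dots,c_z$ are alternately full and empty, the last of these being empty.
\item $R'(X,Y)$ consists of the multisets $B$ satisfying them for which $c_1,\dots,c_z$ are all empty and $0$ has multiplicity $z$.
\end{itemize}
Every member of $R(X,Y)$ or $R'(X,Y)$ has size $k(X,Y)$, and all of them have the same sum. The set $R(X,Y)$ will give the decomposition numbers. We need $R'(X,Y)$ only to fix the powers of $2$.

\begin{propn}\label{moves}
Suppose $Y'$ is obtained from $Y$ by an $i$-step, and $k(X,Y')=k(X,Y)$.
\begin{enumerate}
\item The sets which can be obtained by an $i$-move from members of $R(X,Y)$ are precisely the members of $R(X,Y')$, and each is obtained in just one way.
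\item The same holds for multisets, with $R'$ in place of $R$, provided the move $0\mapsto1$ is forbidden.
\end{enumerate}
\end{propn}

\begin{proof}
First suppose $i\gs1$, so that the hypothesis says that $z$ is unchanged. In both $R$ and $R'$ the state (full or empty) of each free symbol is prescribed, so we can treat the two parts together. There are four possibilities for the symbols at $i$ and $i+1$.

If $+\,\circ$ becomes $\circ\,+$, or $\times\,-$ becomes $-\,\times$, then a circle or cross slides past a single position. Whether it is full or empty, exactly one $i$-move is possible, and this carries its state to the new position.

If $+\,-$ becomes $\circ\,\times$, then a new arc joins $i$ to $i+1$. Two $i$-moves are possible, and they give the two states of this arc.

If $\times\,\circ$ becomes $-\,+$, then an $i$-move is possible exactly when one of $i,i+1$ is full and the other is empty. The move is then unique, and makes both positions single as required. The two symbols are not both free, since $z$ is unchanged. This leaves three cases.
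\begin{itemize}
\item There are arcs $(s,i)$ and $(i+1,t)$. The new diagram has the arc $(s,t)$, and $i,i+1$ have opposite states if and only if $s,t$ do.
\item There is an arc $(s,i)$, and $i+1$ is free. Then $s$ becomes a free $\circ$. As $i+1$ is empty, a move is possible if and only if $i$ is full, that is, $s$ is empty.
\item There is an arc $(i+1,t)$, and $i$ is free. Then $t$ takes the place of $i$ in the list of free crosses. A move is possible if and only if $t$ has the same state as $i$.
\end{itemize}
In each case the states of $i$ and $i+1$ can be recovered from the result.

Now suppose $i=0$, so that the hypothesis says that $z$ increases by $1$. There are two possibilities for position $1$.

If $-$ becomes $\times$, then $1$ is the new first free cross. In part 1 there is exactly one move: $-1\mapsto0$ if $0$ is empty, and $0\mapsto1$ if $0$ is full. So position $1$ acquires the old state of $0$, and the state of $0$ is reversed. In part 2 the move $-1\mapsto0$ empties position $1$ and adds a zero.

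If $\circ$ becomes $+$, then this $\circ$ must lie on an arc $(1,t)$, and $t$ becomes the first free cross. In part 1, if $0$ is full then the only move is $0\mapsto1$, which needs $1$ empty and so $t$ full. If $0$ is empty then the only move is $-1\mapsto0$, which needs $1$ full and so $t$ empty. So $t$ has the old state of $0$, and the state of $0$ is reversed. In part 2 the move $-1\mapsto0$ needs $t$ empty, and adds a zero.

In both possibilities we obtain each member of $R(X,Y')$ or $R'(X,Y')$ once.
\end{proof}

\subsection{Heights}

For a set $B\subseteq\{-n,\dots,n\}$ and $0\ls t\ls n$, define the \emph{height}
\[
H_t=|B\cap\{-t,\dots,t\}|-t-\tfrac12,
\]
and put $\theta(B)=\sum_t|H_t|$. For $t\gs1$, the difference $H_t-H_{t-1}$ is $1$, $0$ or $-1$ according as $t$ is full, single or empty. Let $z(B)$ be the number of changes of sign in $H_0,\dots,H_n$.

Now suppose $|B|\ls n$. Mark a single position $t$ with $+$ if $t\in B$, and with $-$ if $-t\in B$. Mark any other position $t\in[n]$ with $\circ$ if $|H_t|>|H_{t-1}|$, and with $\times$ otherwise. This is the diagram of a pair of subsets of $[n]$, which we call $(X(B),Y(B))$.

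\begin{lemma}\label{heights}
The map $B\mapsto(X(B),Y(B))$ is a bijection from the subsets of $\{-n,\dots,n\}$ of size at most $n$ to the pairs of subsets of $[n]$. If $B$ corresponds to $(X,Y)$, then:
\begin{enumerate}
\item $B$ belongs to $R(X,Y)$, and is the unique member at which $\theta$ is greatest;
\item $z(B)=z(X,Y)$, and $z(B')\gs z(X,Y)$ for every $B'\in R(X,Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $(X,Y)$, and say that an arc $(s,s')$ \emph{covers} $t$ if $s\ls t<s'$. If $t$ is not covered, then $H_t$ is the same for all members of $R(X,Y)$. These uncovered heights start at $\pm\frac12$ and switch between $\frac12$ and $-\frac12$ at each free cross. They then stand at $-\frac12$, and fall by $1$ at each free circle. In particular, every member has at least $z(X,Y)$ changes of sign.

If $t$ is covered, let $(s,s')$ be the outermost arc covering it. Then $H_t$ equals the uncovered height $H_{s-1}$ plus a term $\pm1$ for each arc covering $t$, with sign $+$ when the left end of that arc is full. Hence there is a unique member $B$ which maximises all the $|H_t|$ at once: each arc must be given the sign of the height $H_{s-1}$ on which it stands.

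For this member, $|H_t|$ increases at every circle, decreases at every cross on an arc, and is unchanged at every free cross. The sign changes only at free crosses. So $(X(B),Y(B))=(X,Y)$ and $z(B)=z(X,Y)$. Thus $(X,Y)\mapsto B$ is injective. It is bijective because both sets have $4^n$ elements.
\end{proof}

\subsection{The main theorem}

Let $\mu$ be a strict partition with at most $n$ parts in each window. Put $Y_0=B_0(\mu)$, and for $j\gs1$ put $X_j=X(B_j(\mu))$ and $Y_j=Y(B_j(\mu))$. We call $\mu$ \emph{sparse} if
\begin{equation}\label{sparse}
Y_{j-1}\preccurlyeq X_j^c\qquad\text{for all }j\gs1.
\end{equation}
Equivalently, $|Y_{j-1}|_t+|X_j|_t\ls n-t$ for all $j$ and $t$.

For sparse $\mu$, put $z(\mu)=\sum_{j\gs1}z(X_j,Y_j)$. Let $R(\mu)$ be the set of partitions $\la$ such that $B_0(\la)=Y_0$ and $B_j(\la)\in R(X_j,Y_j)$ for all $j\gs1$. Define $R'(\mu)$ in the same way. All these partitions have the same profile as $\mu$.

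\begin{eg}
For $h=3$, a partition is sparse when its parts differ by at least $3$ and no two multiples of $3$ differ by exactly $3$. These are Schur's partitions, as used in \cite{bmo}.

For $h=7$, the partition $(8,7,6)$ has $B_1=\{1,0,-1\}$, with heights $\frac12,\frac32,\frac12,-\frac12$ and diagram $\circ\times\times$. So $z(8,7,6)=1$ and $R(8,7,6)=\{(8,7,6),(9,7,5)\}$. The partition $(9,7,5)$ has heights $\frac12,-\frac12,\frac12,-\frac12$ and diagram $\times\times\times$. So $z(9,7,5)=3$ and $R(9,7,5)=\{(9,7,5)\}$. Both partitions are sparse.
\end{eg}

For a strict partition $\la$, let $\theta(\la)$ be the sum of $\theta(B_j(\la))$ over those $j\gs1$ with $B_j(\la)$ non-empty. Write $\la\prec\mu$ if $\pr(\la)<\pr(\mu)$, or if $\pr(\la)=\pr(\mu)$ and $\theta(\la)<\theta(\mu)$. By Lemma~\ref{heights}, a sparse partition $\mu$ belongs to $R(\mu)$, and $\la\prec\mu$ for every other $\la\in R(\mu)$.

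\begin{thm}\label{main}
Suppose $h$ is an odd prime and $m\gs4$. There is a bijection $\mu\mapsto\phi(\mu)$ from the sparse partitions of $m$ to $\Phi_m$ with the following property. If $\la$ is a strict partition of $m$ with $\pr(\la)\gs\pr(\mu)$, then
\[
\D_{\la\phi(\mu)}=\begin{cases}2^{z(\mu)/2}&\text{if }\la\in R(\mu)\\0&\text{otherwise.}\end{cases}
\]
In particular, $\D_{\mu\phi(\mu)}=2^{z(\mu)/2}$, and $\D_{\la\phi(\mu)}=0$ unless $\la=\mu$ or $\la\prec\mu$. So the reduced decomposition matrix of $\hs m$ is triangular for any total order refining $\prec$.
\end{thm}

\section{Ladders}\label{ladsec}

\subsection{States and paths}

A \emph{state} is a vector $u=(u_0,\dots,u_n)$ of non-negative integers with $u_{i-1}-u_i\in\{0,1\}$ for $1\ls i\ls n$. We order states componentwise. Each state can be written uniquely as $\st aY$ with $a\gs0$ and $Y\subseteq[n]$, where
\[
\st aY_i=a+|Y|_i.
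\]
Thus $\st aY\ls\st a{Y'}$ if and only if $Y\preccurlyeq Y'$.

A \emph{path} is a sequence of states, each obtained from the one before by adding $1$ to one coordinate. The index of that coordinate is the \emph{residue} of the step. A step of residue $i<n$ fixes $a$ and changes $Y$ by an $i$-step, while a step of residue $n$ increases $a$. Immediately after a step of residue $i$ we have
\begin{equation}\label{after}
u_{i-1}=u_i\quad(\text{if }i>0),\qquad u_i=u_{i+1}+1\quad(\text{if }i<n).
\end{equation}

\begin{lemma}\label{paths}
If $u\ls u'$ are states, then there is a path from $u$ to $u'$.
\end{lemma}

\begin{proof}
Suppose $u\neq u'$. Among the $i$ with $u_i<u'_i$, choose one minimising $2u_i+i$. If $i>0$ and $u_{i-1}=u_i$, then $u_{i-1}<u'_{i-1}$, which contradicts the choice of $i$. If $i<n$ and $u_{i+1}=u_i-1$, then $u_{i+1}<u'_{i+1}$, which again contradicts it. So adding $1$ to $u_i$ gives a state, and we use induction.
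\end{proof}

\subsection{The partition of a state}

Define $g(c)$ for $c\gs1$ by
\[
g(c)=1\quad(1\ls c\ls n+1),\qquad g(c)=c-n\quad(n+1\ls c\ls h),\qquad g(c+h)=g(c)+n.
\]
The \emph{level} of a node is $\lev(r,c)=r-1+g(c)$. As we move one place to the right along a row, the level increases by $1$ if the residue falls, and otherwise stays the same. The nodes with a given level and residue form a \emph{ladder}.

For a state $u$, let $\kappa(u)$ be the set of nodes whose level is at most $u_i$, where $i$ is the residue of the node. A step in a path adds one ladder to $\kappa(u)$.

\begin{lemma}\label{kappa}
Let $y_1>\dots>y_n$ be the elements of $Y\cup(-Y^c)$. Then $\kappa\st aY$ is a strict partition. If $r=a-jn+s\gs1$ with $j\in\bbz$ and $1\ls s\ls n$, then row $r$ has length $\max(0,jh+y_s)$. In particular, for $j\gs1$, row $r$ lies in window $j$ or above if and only if $r\ls a-(j-1)n$.
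\end{lemma}

\begin{proof}
The inequalities defining a state show that each row of $\kappa(u)$ is an initial segment. If $j<0$ then $r>u_0$, so the row is empty. Suppose $j\gs0$.

For $1\ls t\ls n+1$, the node $(r,jh+t)$ has residue $t-1$ and level $a+s$. So it lies in $\kappa\st aY$ if and only if $s\ls|Y|_{t-1}$, that is, $y_s\gs t$. For $j\gs1$ and $0\ls t\ls n$, the node $(r,jh-t)$ has residue $t$ and level $a+s-t$. So it lies in $\kappa\st aY$ if and only if $s\ls t+|Y|_t$, that is, $y_s\gs-t$.
\end{proof}

\begin{rmk}
The partitions $\kappa(u)$ are $h$-bar-cores. Consecutive ones along a path are related by the involutions $\psi_i$ which define the Scopes--Kessar pairs in \cite[Section 4]{fay}.
\end{rmk}

\subsection{Fillings}

Take a path $0=u^0,u^1,\dots,u^N$ with residues $i_1,\dots,i_N$. A \emph{filling} is a sequence of $h$-strict partitions $\varnothing=\nu^0,\nu^1,\dots,\nu^N$ in which $\nu^\tau$ is obtained from $\nu^{\tau-1}$ by adding zero or more $i_\tau$-nodes. We say that row $r$ is \emph{on time} at $\tau$ if $\nu^\tau_r=\kappa(u^\tau)_r$. The next lemma says that a row can never be early, and that a row which falls behind never catches up.

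\begin{lemma}\label{ontime}
In any filling, $\nu^\tau\subseteq\kappa(u^\tau)$ for all $\tau$. A row which is on time at $\tau$ is on time at every earlier point.
\end{lemma}

\begin{proof}
If an $i$-node is added at step $\tau$, define its \emph{delay} to be $u^\tau_i$ minus its level. We claim that delays weakly increase along rows. Suppose $(r,c)$ has residue $i$ and is added at step $\tau$, and $(r,c+1)$ is added at step $\tau'\gs\tau$.
\begin{itemize}
\item If the residue rises, then $u^{\tau'}_{i+1}=u^{\tau'}_i\gs u^\tau_i$ by \eqref{after}, and the level is unchanged.
\item If the residue falls, then $u^{\tau'}_{i-1}=u^{\tau'}_i+1\gs u^\tau_i+1$, and the level increases by $1$.
\item If both residues are $0$, then $u_0^{\tau'}\gs u_0^\tau$, and the level is unchanged.
\end{itemize}
This proves the claim. For $r\gs2$, the node $(r-1,2)$ must be added before $(r,1)$, and the second case shows that the delay of $(r,1)$ is at least that of $(r-1,2)$. The delay of $(1,1)$ is non-negative. So all delays are non-negative, which gives the first statement.

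Now suppose a non-empty row is on time at $\tau$, and let its last node have residue $i$. The next node in the row is not in $\kappa(u^\tau)$, and this forces the level of the last node to equal $u^\tau_i$. So the last node has delay $0$, and hence so does every node in the row. Each of them is therefore added at the step where it enters $\kappa$.
\end{proof}

\section{The monomials}\label{monsec}

\assume{\textbf{Notation for Sections \ref{consec} and \ref{leadsec}.} $\mu$ is a sparse partition, with associated sets $X_j$ and $Y_j$, and $J\gs1$ is minimal such that all parts of $\mu$ are less than $Jh$. We write $k_j=k_j(\mu)$, and $Y_j^\circ$ is obtained from $(X_j,Y_j)$ as in Lemma~\ref{ymin}. For $1\ls j\ls J+1$ we put
\[r_j=k_j+k_{j+1}+\cdots,\qquad a_j=r_j+(j-1)n.\]}

\subsection{The construction}\label{consec}

Note that $Y_J=\emptyset$ and $r_{J+1}=0$. For $1\ls j\ls J$ we have
\begin{equation}\label{chain}
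\st{a_j}{Y_{j-1}}\ \ls\ \st{a_j}{X_j^c}\ \ls\ \st{a_{j+1}}{Y_j^\circ}\ \ls\ \st{a_{j+1}}{Y_j}.
\end{equation}
The first inequality is \eqref{sparse}, and the third is Lemma~\ref{ymin}. The second holds because $a_{j+1}-a_j=n-k_j$, and $Y_j^\circ$ is obtained from $X_j^c$ by deleting $n-k_j$ elements.

By Lemma~\ref{paths} we can choose a path from $0$ to $\st{Jn}\emptyset$ passing through all the states in \eqref{chain}. We call the part from $0$ to $\st{a_1}{Y_0}$ \emph{stage $0$}. The three parts given by \eqref{chain} are \emph{stages $j$(a), $j$(b) and $j$(c)}, and together they form stage $j$.

Let step $\tau$ have residue $i_\tau$, and let $L_\tau$ be the ladder which it adds to $\kappa$. Define $d_\tau$ as follows.
\[
\begin{array}{ll}\hline
\text{stage}&d_\tau\\\hline
0&\text{the number of nodes of }L_\tau\\
j\text{(a)}&\text{the number of nodes of $L_\tau$ in rows }1,\dots,r_j\\
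j\text{(b)}&\text{the number of nodes of $L_\tau$ in rows }1,\dots,r_{j+1}\\
j\text{(c)}&\text{one more than the number of nodes of $L_\tau$ in rows }1,\dots,r_{j+1}\\\hline
\end{array}
\]
Now put
\[
A(\mu)=f_{i_N}^{(d_N)}\cdots f_{i_1}^{(d_1)}\varnothing\in V_\bbz.
\]

Call the rows $r_{j+1}+1,\dots,r_j$ \emph{group $j$}. Lemma~\ref{kappa} gives the following facts.
\begin{enumerate}
\item[(K1)] In $\kappa\st{a_j}Y$, for any $Y$, the rows lying in window $j$ or above are rows $1,\dots,r_j$.
\item[(K2)] In $\kappa\st{a_j}{X_j^c}$, group $j$ lies in window $j$ and occupies the positions $(-X_j)\cup Y_j^\circ$.
\item[(K3)] In $\kappa\st{a_1}{Y_0}$, the parts in window $0$ are the elements of $Y_0$.
\end{enumerate}
The diagram of $(X_j,Y_j^\circ)$ has no crosses, so the set in (K2) is the only member of $R(X_j,Y_j^\circ)$, and also of $R'(X_j,Y_j^\circ)$. By Lemma~\ref{ymin}, Proposition~\ref{moves} applies to every step of stage $j$(c).

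\subsection{Leading terms}\label{leadsec}

\begin{propn}\label{lead}
The monomial $A(\mu)$ has degree $|\mu|$, and has the following properties.
\begin{enumerate}
\item Every partition occurring in $A(\mu)$ has profile at most $\pr(\mu)$.
\item The part of $\pi(A(\mu))$ with profile $\pr(\mu)$ is $2^{z(\mu)/2}\sum_{\la\in R(\mu)}\chi_\la$.
\item The part of $A(\mu)$ with profile $\pr(\mu)$ is congruent modulo $2$ to $\sum_{\la\in R'(\mu)}\la$.
\end{enumerate}
\end{propn}

\begin{proof}
By \eqref{actF}, $A(\mu)$ is a weighted sum over the fillings which add $d_\tau$ nodes at each step $\tau$. We consider only these fillings. Call one \emph{tight} if it has the following form.
\begin{itemize}
\item In stage $0$ all rows are on time.
\item In stage $j$(a), rows $1,\dots,r_j$ are on time and the other rows do not change.
\item In stages $j$(b) and $j$(c), rows $1,\dots,r_{j+1}$ are on time. The only other change is that one node is added to group $j$ at each step of stage $j$(c).
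\end{itemize}
Stage $j$(c) has no steps of residue $n$. So a tight filling determines, for each $j$, a sequence of moves in window $j$. This sequence starts from $(-X_j)\cup Y_j^\circ$, and its residues are those of stage $j$(c). Conversely, any choice of such sequences gives a tight filling. Indeed, by (K1) the three sets of rows (above, in and below group $j$) lie in different windows during stage $j$(c), the rows below group $j$ lie below window $j$ throughout stage $j$, and in stage $j$(b) only the top rows grow.

By Proposition~\ref{moves} and (K3), some tight filling ends at $\mu$. So $A(\mu)$ has degree $|\mu|$, and every tight filling ends at a partition with profile $\pr(\mu)$.

\smallskip
We now show that any filling ends at a partition $\nu$ with $\pr(\nu)\ls\pr(\mu)$, and that equality forces the filling to be tight. For $1\ls j\ls J+1$, say that the filling is \emph{$j$-good} if rows $1,\dots,r_j$ are on time at the end of stage $j-1$, and all later nodes are added in these rows. Every filling is $(J+1)$-good, and by Lemma~\ref{ontime} and (K1), $\nu$ has no parts above window $J$.

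Suppose the filling is $(j+1)$-good, where $1\ls j\ls J$. By (K1) and Lemma~\ref{ontime}, the rows of $\nu$ above window $j$ are exactly rows $1,\dots,r_{j+1}$, and these rows are on time throughout stage $j$. So the remaining rows receive no nodes in stage $j$(b), one node at each step of stage $j$(c), and none after that.

All the steps of residue $n$ in stage $j$ belong to stage $j$(b). Hence these remaining rows never change window after the start of stage $j$. At that point the rows after row $r_j$ lie below window $j$, by (K1) and Lemma~\ref{ontime}. Therefore $k_j(\nu)\ls k_j$.

If $k_j(\nu)=k_j$, then $s_j(\nu)$ is the total length of group $j$. This is at most the total length of group $j$ in $\kappa\st{a_j}{X_j^c}$ plus the number of steps in stage $j$(c). A tight filling attains this bound, so the bound equals $s_j(\mu)$. Equality requires that group $j$ is on time at the end of stage $j$(a), and that it receives every extra node in stage $j$(c). In that case Lemma~\ref{ontime} shows that rows $1,\dots,r_j$ are on time throughout stage $j$(a), so they receive all the nodes added in that stage. Thus the filling is $j$-good, and has the tight form in stage $j$.

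By downward induction on $j$, either $\pr(\nu)<\pr(\mu)$ or the filling has the tight form in stages $1,\dots,J$. Stage $0$ always has the tight form, by Lemma~\ref{ontime} and the choice of $d_\tau$. This proves part 1, and shows that only tight fillings contribute to parts 2 and 3.

\smallskip
It remains to find the weight of a tight filling. A row which is on time receives its nodes in columns $j'h$ and $j'h+1$ at the same step, so it contributes no factor in \eqref{actF} or \eqref{actG}. The only factors come from the extra nodes of residue $0$. Stage $j$(c) has $|Y_j|-|Y_j^\circ|=z(X_j,Y_j)$ steps of residue $0$.

In \eqref{actG} each such node contributes $\sqrt2$, and only fillings by strict partitions occur. So part 2 follows from Proposition~\ref{moves}(1). In \eqref{actF} the move $-1\mapsto0$ contributes $1$, and the move $0\mapsto1$ contributes an even number. So part 3 follows from Proposition~\ref{moves}(2).
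\end{proof}

\subsection{Linear independence}

\begin{cory}\label{indep}
For each sparse $\mu$, the vector $\pi(A(\mu))$ equals $2^{z(\mu)/2}\chi_\mu$ plus a non-negative combination of $\chi_\la$ with $\la\prec\mu$. The vectors $A(\mu)$ are linearly independent, and remain so in $V_\bbz/2V_\bbz$.
\end{cory}

\begin{proof}
The first statement follows from Proposition~\ref{lead} and Lemma~\ref{heights}, and implies linear independence.

For the last statement it is enough to work in the $\bbz$-span of the $h$-strict partitions modulo $2$. The function $\sum_{a\in B}|a|$ has a unique maximum on $R'(X,Y)$, at the member in which every arc has its right end full. This member determines $(X,Y)$. The single positions are visible, and $z$ is the multiplicity of $0$. The arcs are recovered by working from left to right and joining each full position to the nearest unused empty position on its left. The free crosses are then the first $z$ unused empty positions.

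Now compare partitions first by profile, and then by the sum of this function over all windows. By Proposition~\ref{lead}, each $A(\mu)$ has a unique greatest term modulo $2$, and this term determines $\mu$.
\end{proof}

\section{Counting sparse partitions}\label{countsec}

Let $U_B$ be the algebra generated by $f_0,\dots,f_{n-1}$, and $U_C$ the algebra generated by $f_1,\dots,f_n$. The corresponding subdiagrams have types $B_n$ and $C_n$. For $J\gs1$, put
\[
V^J=(U_CU_B)^J\varnothing.
\]

\begin{lemma}\label{demazure}
$\dim V^J=\binom hn^J$.
\end{lemma}

\begin{proof}
The space $V^J$ is a Demazure module. By the Demazure character formula \cite{kash,kumar}, its character is $(\Delta_C\Delta_B)^Je^{\Lambda_0}$, where $\Delta_B$ and $\Delta_C$ are the Demazure operators for the longest elements of the two finite Weyl groups. Each of these operators commutes with multiplication by invariants of its Weyl group, and sends a dominant weight to the corresponding irreducible character.

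Set $e^\delta=1$, where $\delta=2\alpha_0+\dots+2\alpha_{n-1}+\alpha_n$ is the null root, and write
\[
e^{-\alpha_0}=x_1,\qquad e^{-\alpha_i}=x_{i+1}/x_i\quad(0<i<n),\qquad e^{-\alpha_n}=x_n^{-2}.
\]
Both Weyl groups act on Laurent polynomials in $x_1,\dots,x_n$ by permuting and inverting the variables, so they have the same invariants there.

For $B_n$, the weight $\Lambda_0$ is the highest weight of the spin module, so $\Delta_Be^{\Lambda_0}=e^{\Lambda_0}\prod_t(1+x_t)$. For $C_n$, the weight $\Lambda_0$ is invariant. The $k$th elementary symmetric polynomial in the $x_t$ is the character of the $A_{n-1}$-module with highest weight $x_1\cdots x_k$. So $\Delta_C$ sends it to the character of the $k$th fundamental module of $C_n$, which has dimension $\binom{2n}k-\binom{2n}{k-2}$. (For $k=0$ this is the trivial module.)

Hence $\Delta_C\Delta_Be^{\Lambda_0}=e^{\Lambda_0}\xi$, where $\xi$ is an invariant character of dimension $\binom{2n}n+\binom{2n}{n-1}=\binom hn$. As $\xi$ commutes with both operators, the character of $V^J$ is $e^{\Lambda_0}\xi^J$.
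\end{proof}

\begin{lemma}\label{count}
There are exactly $\binom hn^J$ sparse partitions with all parts less than $Jh$. For each such partition $\mu$, we have $A(\mu)\in V^J$.
\end{lemma}

\begin{proof}
A set $B$ with $|B|\ls n$ consists of negative numbers if and only if $Y(B)=\emptyset$. So by Lemma~\ref{heights}, these partitions correspond to arbitrary sequences of $J$ pairs $(Y_0,X_1),\dots,(Y_{J-1},X_J)$, each satisfying \eqref{sparse}.

Encode a pair $(Y,X)$ as a walk with $2n$ steps. For $t=n,n-1,\dots,1$, take two steps, the first down if $t\in Y$ and up otherwise, and the second down if $t\in X$ and up otherwise. The condition $Y\preccurlyeq X^c$ says that the height is non-negative after each even number of steps, or equivalently that it is always at least $-1$. Putting an up step at the start gives a bijection with the non-negative walks of length $2n+1$. There are $\binom{2n+1}n$ of these.

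For the second statement we may take $J$ minimal, since the spaces $V^J$ increase with $J$. In any path from $0$, the steps of residues $i$ and $i+1$ alternate, starting with $i$. So any two paths from $0$ to $\st{Jn}\emptyset$ differ only by interchanging adjacent steps whose residues differ by at least $2$, and the corresponding generators commute. We may therefore rearrange the factors of $A(\mu)$ to follow a path through
\[
\st0\emptyset\ls\st0{[n]}\ls\st n\emptyset\ls\st n{[n]}\ls\dots\ls\st{Jn}\emptyset.
\]
The segments of this path alternately avoid the residue $n$ and the residue $0$.
\end{proof}

\begin{thm}\label{basis}
For every odd $h\gs3$ and every $m$, the vectors $A(\mu)$, for $\mu$ a sparse partition of $m$, form a basis of $V_m$.
\end{thm}

\begin{proof}
By Corollary~\ref{indep} and Lemmas \ref{demazure} and \ref{count}, the $A(\mu)$ with all parts of $\mu$ less than $Jh$ form a basis of $V^J$. These vectors are homogeneous, and $V_m\subseteq V^J$ when $J>m$.
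\end{proof}

\section{Application to spin decomposition numbers}\label{spinsec}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mu$ be a sparse partition of $m$. By Theorem~\ref{bk}, $\pi(A(\mu))$ is a combination of the $P_\phi$ with non-negative integer coefficients, and each $P_\phi$ is a non-negative combination of the $\chi_\la$. So no cancellation occurs. By Corollary~\ref{indep}, some $P_\phi$ in this combination involves $\chi_\mu$, and otherwise involves only $\chi_\la$ with $\la\prec\mu$. Choose such a $\phi$, and call it $\phi(\mu)$.

The vector $P_{\phi(\mu)}$ determines $\mu$, so the map $\mu\mapsto\phi(\mu)$ is injective. It is bijective because, by Theorems \ref{bk} and \ref{basis}, both sets have size $\dim V_m$. Write $P_\mu=P_{\phi(\mu)}$. Since $P_\nu$ involves $\chi_\nu$, we have
\[
\pi(A(\mu))=g_{\mu\mu}P_\mu+\sum_{\nu\prec\mu}g_{\mu\nu}P_\nu
\]
with non-negative integers $g_{\mu\nu}$.

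Comparing coefficients of $\chi_\mu$ gives $g_{\mu\mu}\D_{\mu\phi(\mu)}=2^{z(\mu)/2}$. The square of $\D_{\mu\phi(\mu)}$ is an integer, so $g_{\mu\mu}$ is a power of $2$. On the other hand, the $A(\mu)$ are linearly independent in $V_\bbz/2V_\bbz$, and the $P_\mu$ form a $\bbz$-basis of $\pi(V_\bbz\cap V_m)$. So the triangular matrix $(g_{\mu\nu})$ has odd determinant. Hence $g_{\mu\mu}=1$ for all $\mu$.

By Proposition~\ref{lead}, it now suffices to show that $g_{\mu\nu}=0$ whenever $\nu\neq\mu$ and $\pr(\nu)=\pr(\mu)$. We use induction on $\mu$ with respect to $\prec$. Suppose $g_{\mu\nu}>0$ for such a $\nu$. By induction, the part of $P_\nu$ with profile $\pr(\mu)$ is $2^{z(\nu)/2}\sum_{\la\in R(\nu)}\chi_\la$. Comparing this with Proposition~\ref{lead}(2) gives
\[
R(\nu)\subseteq R(\mu),\qquad z(\nu)\ls z(\mu).
\]
In particular $\nu\in R(\mu)$. By Lemma~\ref{heights}(2) we have $z(B_j(\nu))\gs z(B_j(\mu))$ for each $j\gs1$, so equality holds for each $j$.

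The sets $B_j(\nu)$ and $B_j(\mu)$ also have the same size and the same single positions. The size is the number of single positions plus $z$ plus twice the number of arcs, so their diagrams have the same number of arcs. Hence $|R(\nu)|=|R(\mu)|$, and so $R(\nu)=R(\mu)$. Taking the greatest element of this set gives $\nu=\mu$, a contradiction.
\end{proof}

It follows that the restrictions to $h$-regular elements of the $\chi_\mu$, for $\mu$ sparse, form a basis for the span of $\Phi_m$. The unreduced decomposition matrix of $\hs m$ is block triangular, with diagonal blocks of size at most $2\times2$. By Clifford theory the same is true for the spin characters of the double cover of the alternating group. The proof also gives a computable upper bound for every decomposition number: $\D_{\la\phi(\mu)}$ is at most the coefficient of $\chi_\la$ in $\pi(A(\mu))$.

\begin{eg}
Take $h=5$, and the block with bar-core $(1)$ and bar-weight $2$. Its sparse partitions are
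\[
(6,5),\quad(7,3,1),\quad(8,2,1),\quad(10,1),\quad(11),
\]
with diagonal entries $\sqrt2,1,1,\sqrt2,1$. These agree with the last non-zero entries in the five columns of the type $A^{(2)}_4$ matrix in \cite[Figure 1]{fay}, after setting $q=1$ and applying $\pi$.
\end{eg}

Our last example shows that for $h=7$ the irreducible Brauer characters cannot be labelled by dominance-maximal constituents.

\begin{eg}
Take $h=7$ and $m=21$. For both $(8,7,6)$ and $(9,7,5)$, stage $0$ produces the bar-core $(6,5,4)$, and
\[
A(8,7,6)=f_1f_0f_2f_1f_0^{(2)}(6,5,4),\qquad A(9,7,5)=f_0f_1f_0f_2f_1f_0\,(6,5,4).
\]
Since $f_3$ does not appear, every term with at most three parts has the same profile as $(9,7,5)$. So by Theorem~\ref{main}, modulo characters labelled by partitions with at least four parts,
\[
P_{(8,7,6)}\equiv\sqrt2\,\chi_{(8,7,6)}+\sqrt2\,\chi_{(9,7,5)},\qquad P_{(9,7,5)}\equiv2\sqrt2\,\chi_{(9,7,5)}.
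\]
Thus $\phi(8,7,6)$ and $\phi(9,7,5)$ both occur in $\chi_{(9,7,5)}$, and neither occurs in a character with a more dominant label. The matrix is triangular because $(9,7,5)\prec(8,7,6)$, which reverses the dominance order on this pair.
\end{eg}

\end{document}
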